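\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand{\theenumi}{{\upshape(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\rk}{rk}
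\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{A Lefschetz theorem for morphisms to algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14A20; Secondary 14C22, 14D23, 14J60, 14M10}
\keywords{Algebraic stacks, Hom-stacks, Lefschetz theorems, complete intersections, Frobenius}

\begin{abstract}
We prove Grothendieck--Lefschetz and Noether--Lefschetz theorems for morphisms of bounded height from complete intersections of large degrees to complex algebraic stacks with affine diagonal. The main ingredient is a boundedness theorem for sheaves on complete intersections that is uniform in the multidegree.
\end{abstract}

\maketitle

\section{Introduction}
Grothendieck's Lefschetz theorems say that line bundles and finite \'etale covers of an ample divisor of large enough dimension come from the ambient variety \cite{SGA2}. These objects are morphisms to classifying stacks, and one can ask the same question for morphisms to any algebraic stack $X$ \cite[Question~1.4]{Litt}.

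Tannaka duality addresses one half of this question. Hall and Rydh \cite{HR} identify morphisms to a noetherian stack with affine stabilizers with tensor functors on coherent sheaves. Thus morphisms can be algebraized whenever coherent sheaves can, which is how they prove that Hom-stacks are algebraic. This principle needs a morphism on \emph{every} infinitesimal neighborhood of the subvariety. In this article we start with a morphism on the subvariety alone. We show that, on a complete intersection of large degrees, a numerical bound removes all obstructions to extending it.

We work over $\CC$. Fix a smooth connected projective variety $Z$ of dimension $n$ and a very ample line bundle $\sO(1)$ with class $H$. A \emph{complete intersection} $D\subseteq Z$ is the zero scheme of sections $\theta_l\in H^0(Z,\sO(d_l))$, $1\leq l\leq c$. It is always assumed to be smooth of dimension $n-c\geq 2$. We put $d(D)=\min_l d_l$. For a non-zero torsion-free sheaf $E$ on $D$, let
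\[
\mu(E)=\frac{c_1(E)\cdot H^{\dim D-1}}{\rk E\cdot\deg D},\qquad
\kappa(E)=-\frac{\ch_2(E)\cdot H^{\dim D-2}}{\deg D}.
\]
The \emph{height} of a coherent sheaf $G$ with reflexive hull $E$ is
\[
h(G)=\max\{\rk E,\ \mu_{\max}(E),\ -\mu_{\min}(E),\ \kappa(E)\},
\]
and is $0$ if $E=0$. With this normalization, the restrictions of a fixed vector bundle on $Z$ to all complete intersections have bounded height. Our main result is a converse.

\begin{theorem}\label{T:main}
Let $X$ be an algebraic stack of finite type over $\CC$ with affine diagonal. There is a coherent sheaf $\sF$ on $X$ such that, for every $C$, the following holds for some integer $d_0$. Let $D\subseteq Z$ be a complete intersection with $d(D)\geq d_0$ and let $f\colon D\to X$ be a morphism with $h(f^*\sF)\leq C$.
\begin{enumerate}
\item\label{TI:nbhd} If $\dim D\geq 5$, or if $\dim D\geq 3$ and $D$ is general, then $f$ extends to a Zariski neighborhood of $D$ in $Z$.
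\item\label{TI:codim} If $\dim D\geq 3$, or if $D$ is very general, then there is an open subset $U\subseteq Z$, with $D\setminus U$ of codimension at least $2$ in $D$, such that $f|_{D\cap U}$ extends to $U$.
\end{enumerate}
\end{theorem}

The codimension of $D$ is arbitrary, no relation between the degrees $d_l$ is required, and the genericity conditions do not depend on $f$. The stack $X$ may be singular and non-separated, may have stabilizers of positive dimension, and need not be a quotient stack. The dimension bounds cannot be lowered, and \ref{TI:nbhd} fails for quasi-affine diagonals (Section~\ref{S:counter}). For the wider class of stacks considered in \cite{HR}, morphisms still extend generically.

\begin{theorem}\label{T:affstab}
Let $X$ be an algebraic stack of finite presentation over $\CC$ with affine stabilizers. Then Theorem~\ref{T:main}\ref{TI:codim} holds for $X$, with the conclusion on the codimension of $D\setminus U$ replaced by $D\cap U\neq\emptyset$.
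\end{theorem}

Both theorems rest on the following result, in which the degrees need not be large. A sheaf is \emph{generated in codimension one} if its global sections generate it outside a closed subset of codimension at least $2$.

\begin{theorem}\label{T:uniform}
For all $r$ and $M$ there is a constant $A$ with the following property. Let $D\subseteq Z$ be a complete intersection on which every prime divisor has degree at least $d_1\cdots d_c$; this is automatic if $\dim D\geq 3$. Let $E$ be a reflexive sheaf of rank $r$ on $D$ with Harder--Narasimhan slopes in $[-M,M]$, and put $\kappa=\max\{1,\kappa(E)\}$.
\begin{enumerate}
\item\label{TI:gen} If $m\geq A\kappa$, then $E(m)$ and $E^\vee(m)$ are generated in codimension one.
\item\label{TI:ext} If $d(D)\geq A\kappa$, then $E$ is, outside a closed subset of codimension at least $2$ in $D$, the restriction of a vector bundle on an open subset of $Z$.
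\end{enumerate}
\end{theorem}

The constant $A$ is explicit and independent of $D$. By contrast, the twist at which Riemann--Roch produces sections grows with the canonical class of $D$.

\subsection*{Main applications}
For quotient stacks, $\sF$ can be made explicit.

\begin{corollary}\label{C:quotient}
Let $X=[W/\GL_r]$ with $W$ quasi-affine of finite type. Then Theorem~\ref{T:main} holds with $\sF$ the tautological bundle of rank $r$.
\end{corollary}

Taking $W$ to be a point gives Grothendieck--Lefschetz and Noether--Lefschetz theorems for vector bundles of any rank, with no cohomological hypotheses. Other choices of $W$ give the same for principal bundles under reductive groups, finite flat covers, Azumaya algebras and quiver bundles. For projective Deligne--Mumford stacks in the sense of \cite{Kresch}, such as the stack $\overline{\mathcal{M}}_g$ of stable curves, a single degree suffices.

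\begin{corollary}\label{C:DM}
Let $X$ be a projective Deligne--Mumford stack and let $L$ be the pullback of an ample line bundle on its coarse space. Then Theorem~\ref{T:main} holds with the condition $h(f^*\sF)\leq C$ replaced by $\mu(f^*L)\leq C$.
\end{corollary}

\subsection*{On the proof}
There are three steps.
\begin{enumerate}
\item Suppose that $E$ is self-dual and let $\lambda$ be the first twist at which it is generated in codimension one. We cut down to a surface, reduce modulo $p$, and pull back along the Frobenius of $Z$. Generation at twist $\lambda$ gives a vanishing theorem, and failure of generation at twist $\lambda-1$ gives an inequality. Together they bound $\lambda$. The canonical class of the surface disappears in the limit over powers of Frobenius. (Sections~\ref{S:mainlemma} and~\ref{S:bounded})
\item We extend to $Z$ the part of the tensor functor $f^*$ that encodes a smooth presentation of $X$. Flat descent along an ultraproduct of local rings shows that the result defines a morphism near the points of $D$ of small codimension. (Sections~\ref{S:ultra} and~\ref{S:extension})
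\item At points of codimension at least $3$, the extension exists for reasons of depth. (Section~\ref{S:extension})
\end{enumerate}

\subsection*{Open questions}
Our proof gives no value for $d_0$, and we only prove existence of extensions.

\begin{question}
Can $d_0$ in Theorem~\ref{T:main} be bounded by a polynomial in $C$? In case \ref{TI:nbhd}, is the germ of the extension unique, and does it exist in families?
\end{question}

\subsection*{Relation to other work}
Sommese \cite{Sommese} extends morphisms from an ample divisor to a variety of small dimension. Litt \cite{Litt} treats smooth Deligne--Mumford targets under a positivity hypothesis on $f^*\Omega_X\otimes N_{D/Z}$. Their results do not require large degree and give extensions to all of $Z$, so ours do not contain them. Tannakian algebraization of morphisms is developed in \cite{Lurie,HR,BHL}.

Earlier Lefschetz theorems for vector bundles assume vanishing of cohomology \cite{SGA2,MRR,BR,Ces} or global generation and small regularity \cite{Reg}. Closest in spirit to our numerical hypothesis are the work of Feyzbakhsh and Thomas \cite{FT} on line bundles on surfaces of large degree, and the theorem of Chen and Yang \cite{CY} that subvarieties of small degree in a general hypersurface of large degree are cut out from projective space.

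Several of our tools are borrowed. The filtration of a Frobenius thickening of a complete intersection is familiar from the rigidity of Frobenius \cite{AM,DLM}, and Frobenius is applied to Lefschetz theorems in \cite{BdJ,Litt}. Recovering a morphism from the pullback of the algebra of a presentation is Lurie's method \cite{Lurie}. The use of flatness of ultraproducts to obtain uniform bounds goes back to van den Dries and Schmidt \cite{vdDS}. Step (iii) follows \cite{SGA2}.

\section{Complete intersections}\label{S:ci}
Let $e=H^n$, so that $\deg D=e\,d_1\cdots d_c$. Subvarieties are irreducible.

\begin{lemma}\label{L:forms}
If $a<d(D)$, then $H^0(Z,\sO(a))\to H^0(D,\sO(a))$ is bijective.
\end{lemma}
\begin{proof}
The Koszul resolution of $I_D(a)$ has $c\leq n-2$ terms. They are sums of negative line bundles, so by Kodaira vanishing they have no cohomology below degree $n$. Hence $H^0(I_D(a))=H^1(I_D(a))=0$.
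\end{proof}

\begin{definition}
We say that $D$ \emph{has no small divisors} if every prime divisor on $D$ has degree at least $d_1\cdots d_c$. For $j\in\{1,2\}$ and $\Delta\geq 1$, we say that $D$ is \emph{$(j,\Delta)$-admissible} if $d(D)>\Delta$ and, for each $t\leq j+1$, every subvariety of $Z$ of degree at most $\Delta$ and codimension at least $t$ meets $D$ in codimension at least $t$.
\end{definition}

\begin{proposition}\label{P:admissible}
If $\dim D\geq 3$, then $D$ has no small divisors. For fixed $\Delta$ and sufficiently large $d(D)$, the following also hold.
\begin{enumerate}
\item A very general surface $D$ has no small divisors.
\item If $D$ has no small divisors, then it is $(1,\Delta)$-admissible.
\item If $\dim D\geq 5$, or if $\dim D\geq 3$ and $D$ is general, then $D$ is $(2,\Delta)$-admissible.
\end{enumerate}
\end{proposition}
\begin{proof}
If $2t<\dim D$, then $H^{2t}(Z,\ZZ)\to H^{2t}(D,\ZZ)$ is bijective \cite[Thm.~7.1.1]{Laz}. The degree of every subvariety of codimension $t$ in $D$ is then divisible by $d_1\cdots d_c$. This proves the first assertion.

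In (i), $D$ is a very general member of $|\sO_{D'}(d_c)|$ on a smooth complete intersection threefold $D'$. For large $d(D)$ the sheaf $\omega_{D'}(d_c)$ is globally generated, so $\operatorname{Pic}D'\to\operatorname{Pic}D$ is bijective \cite[Thm.~1]{RS}. The divisibility therefore holds for curves on $D$.

Now let $W\subseteq Z$ be a subvariety of degree at most $\Delta$ and codimension at least $t$. Suppose that $W\cap D$ has a component $Y$ of codimension less than $t$ in $D$. Put $W_0=W$ and let $W_l$ be a component of $W_{l-1}\cap V(\theta_l)$ containing $Y$, so that $W_c=Y$. Since $\dim W-\dim Y<c$, we have $W_l=W_{l-1}$ for some $l$. B\'ezout's theorem gives
\[
\deg Y\leq \Delta\, d_1\cdots d_c/d(D)<d_1\cdots d_c .
\]
This proves (ii), and (iii) when $\dim D\geq 5$.

If $\dim D\geq 3$ and $t\leq 3$, then $\dim Y\geq 1$. Thus $\theta_l$ vanishes on the positive-dimensional variety $W_{l-1}$, which imposes more than $d_l$ conditions. Given $W$ and $\theta_1,\dots,\theta_{l-1}$, there are finitely many possibilities for $W_{l-1}$. So each $W$ excludes a set of tuples $(\theta_l)$ of codimension greater than $d(D)$. The varieties $W$ form a bounded family, and (iii) follows once $d(D)$ exceeds its dimension.
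\end{proof}

\section{The Main Lemma}\label{S:mainlemma}
In this section only, the ground field is algebraically closed of characteristic $p>0$. Fix an integer $m_Z\geq 0$ such that $\omega_Z^{-1}(m_Z-n)$ is ample. Let $S\subseteq Z$ be a smooth connected complete intersection surface of multidegree $d=(d_1,\dots,d_{n-2})$ and put $\delta=\deg S$. The letter $q$ denotes a power of $p$, and $G^{(q)}$ is the pullback of a vector bundle $G$ on $S$ along the $q$-power Frobenius of $S$. For an inclusion of locally free sheaves $E'\subseteq E$ on $S$, set
\[
u_q(j)=h^0\bigl(E^{(q)}(j)\bigr)-h^1\bigl(E^{(q)}(j)\bigr)-h^0\bigl(E'^{(q)}(j)\bigr).
\]

\begin{lemma}\label{L:thickening}
Let $b$ be an integer with $H^0(E'(b+m_Z))=H^0(E(b+m_Z))$. Then, for all sufficiently large $q$,
\[
\sum_{\alpha\in\{0,\dots,q-1\}^{n-2}}u_q(qb-\alpha\cdot d)\leq 0 .
\]
\end{lemma}
\begin{proof}
Let $\Fr\colon Z\to Z$ be the $q$-power Frobenius, which is finite and flat. Regard a vector bundle $G$ on $S$ as a sheaf on $Z$. Then $\Fr^*G$ is a vector bundle on $V(\theta_1^q,\dots,\theta_{n-2}^q)$ that restricts to $G^{(q)}$ on $S$. As the $\theta_l$ form a regular sequence, the monomials $\theta^\alpha$ give a filtration of $\Fr^*(G(b))$ with quotients $G^{(q)}(qb-\alpha\cdot d)$. In short exact sequences $h^0$ is subadditive and $h^0-h^1$ is superadditive. The sum in the statement is therefore at most
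\[
h^0\bigl(Z,\Fr^*(E(b))\bigr)-h^0\bigl(Z,\Fr^*(E'(b))\bigr).
\]
We show that this difference is zero.

By duality, $(\Fr_*\sO_Z)^\vee=\Fr_*(\omega_Z^{1-q})$. For $1\leq i\leq n$ and large $q$, Serre vanishing gives
\[
H^i\bigl(Z,(\Fr_*\sO_Z)^\vee(m_Z-i)\bigr)=H^i\bigl(Z,\omega_Z\otimes(\omega_Z^{-1}(m_Z-i))^{\otimes q}\bigr)=0.
\]
So $(\Fr_*\sO_Z)^\vee(m_Z)$ is $0$-regular, hence globally generated, and there is a locally split injection $\Fr_*\sO_Z\to\sO(m_Z)^{\oplus N}$. Let $Q=E/E'$. The composition
\[
H^0(E(b)\otimes \Fr_*\sO_Z)\to H^0(Q(b)\otimes \Fr_*\sO_Z)\hookrightarrow H^0(Q(b+m_Z))^{\oplus N}
\]
factors through $H^0(E(b+m_Z))^{\oplus N}$, so it vanishes by hypothesis. Thus $E'(b)\otimes\Fr_*\sO_Z$ and $E(b)\otimes\Fr_*\sO_Z$ have the same sections. We conclude by the projection formula.
\end{proof}

\begin{lemma}[Main Lemma]\label{L:main}
Let $E$ be a self-dual vector bundle of rank $r\geq 1$ on $S$ with trivial determinant and $\ch_2(E)=-\kappa\delta$. Let $\mu\geq 1$ and $0<\eta\leq 1$ be real numbers and let $\lambda$ be an integer. Suppose that there exist
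\begin{enumerate}
\item\label{LI:curve} a smooth connected curve $\Gamma\in|\sO_S(a)|$ such that, for all $q$, every non-zero subsheaf of $E^{(q)}|_\Gamma$ satisfies $\deg/\rk\leq q\mu a\delta$;
\item\label{LI:gen} a map $\sO_S^{\oplus(r+1)}\to E(\lambda)$ that is surjective outside a finite set; and
\item\label{LI:sub} a locally free subsheaf $E'\subseteq E$ of rank $r$ such that $E'|_\Gamma\to E|_\Gamma$ is injective, $c_1(E')\cdot H\leq-\eta\delta$, and $H^0(E'(\lambda-1))=H^0(E(\lambda-1))$.
\end{enumerate}
Then
\[
\lambda\leq\max\bigl\{2m_Z+2,\ 4\eta^{-1}(4r+8)^{n-2}(\kappa+r^3\mu^2)\bigr\}.
\]
\end{lemma}
\begin{proof}
We may assume that $\lambda\geq 2m_Z+2$. Write $w=j/q$, $w_+=\max\{w,0\}$ and $\beta=r^3\mu^2/2$. The error terms below may depend on $S$, $E$, $E'$ and $\Gamma$, and are uniform for $w$ in a bounded interval.

\medskip\noindent\emph{Claim 1.} $u_q(j)\geq\delta q^2(\eta w_+-\kappa-2\beta)-O(q)$.

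\smallskip\noindent\emph{Proof of Claim 1.}
Let $(G,\sigma)$ be $(E,0)$ or $(E',-\eta)$. Write the Harder--Narasimhan slopes $\deg/\rk$ of $G^{(q)}|_\Gamma$, with multiplicity, as $qa\delta\nu_1,\dots,qa\delta\nu_r$. Then $\nu_i\leq\mu$ and $\sum\nu_i\leq\sigma$. A semistable bundle of rank $\rho$ and slope $s$ on a curve has $h^0\leq\rho(s+1)_+$. Restricting repeatedly to $\Gamma$ gives
\[
h^0\bigl(G^{(q)}(j)\bigr)\leq\sum_{i=1}^r\sum_{l\geq 0}\bigl(a\delta(j-la+q\nu_i)+1\bigr)_+
\leq\frac{\delta q^2}{2}\sum_{i=1}^r(w+\nu_i)_+^2+O(q).
\]
This remains true if we increase the $\nu_i$, so we may assume that $\nu_i\leq\mu$ and $\sum\nu_i=\sigma$. Then $|\nu_i|\leq r\mu$, and hence
\begin{equation}\label{E:h0}
h^0\bigl(G^{(q)}(j)\bigr)\leq\delta q^2\bigl(rw_+^2/2+\sigma w_++\beta\bigr)+O(q).
\end{equation}
Embed $\omega_S$ in a fixed power of $\sO_S(1)$. As $E$ is self-dual, Serre duality and \eqref{E:h0} give
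\[
h^2\bigl(E^{(q)}(j)\bigr)\leq\delta q^2\bigl(r(-w)_+^2/2+\beta\bigr)+O(q).
\]
By Riemann--Roch, $\chi(E^{(q)}(j))=\delta q^2(rw^2/2-\kappa)+O(q)$. Therefore
\[
(h^0-h^1)\bigl(E^{(q)}(j)\bigr)\geq\delta q^2\bigl(rw_+^2/2-\kappa-\beta\bigr)-O(q).
\]
Now subtract \eqref{E:h0} for $G=E'$. $\triangle$

\medskip\noindent\emph{Claim 2.} Let $\Lambda=(r+1)\lambda+1$. If $q$ is large, then $u_q(j)\geq 0$ for all $j\leq-\Lambda q$.

\smallskip\noindent\emph{Proof of Claim 2.}
Since $E'^{(q)}\subseteq E^{(q)}$, it is enough to show that $H^1(E^{(q)}(j))=0$, or dually that $H^1(E^{(q)}\otimes\omega_S(-j))=0$. By \ref{LI:gen}, there is a map $\sO_S(-\lambda q)^{\oplus(r+1)}\to E^{(q)}$ whose image $I$ has finite colength. Its kernel is reflexive of rank one, and comparing determinants shows that it is $\sO_S(-(r+1)\lambda q)$. For large $q$, Serre vanishing gives
\[
H^1\bigl(\omega_S(-j-\lambda q)\bigr)=H^2\bigl(\omega_S(-j-(r+1)\lambda q)\bigr)=0,
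\]
because both twists are at least $q$. So $H^1(I\otimes\omega_S(-j))=0$, and this group surjects onto $H^1(E^{(q)}\otimes\omega_S(-j))$. $\triangle$

\medskip
By \ref{LI:sub}, Lemma~\ref{L:thickening} applies with $b=\lambda-1-m_Z$. By Claim~2 we may discard the terms with $w<-\Lambda$. Apply Claim~1 to the other terms, divide by $\delta q^n$, and let $q$ tend to infinity. Writing $v(y)$ for the volume of $\{t\in[0,1]^{n-2}:t\cdot d\leq y\}$, we obtain
\begin{equation}\label{E:integral}
\eta\int_{[0,1]^{n-2}}(b-t\cdot d)_+\,dt\leq(\kappa+2\beta)\,v(b+\Lambda).
\end{equation}
Since $b\geq\lambda/2$, the integral is at least $(\lambda/4)\,v(\lambda/4)$, which is positive. Rescaling $t$ shows that $v(sy)\leq s^{n-2}v(y)$ for $s\geq 1$, whatever the multidegree. As $b+\Lambda\leq(r+2)\lambda$, we get $v(b+\Lambda)\leq(4r+8)^{n-2}v(\lambda/4)$. Substituting these two estimates into \eqref{E:integral} proves the lemma.
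\end{proof}

\section{Bounded sheaves}\label{S:bounded}
We return to the complex numbers.

\begin{proof}[Proof of Theorem~\ref{T:uniform}\ref{TI:gen}]
Replacing $E$ with $E\oplus E^\vee$ doubles $r$ and $\kappa(E)$ and keeps the slopes in $[-M,M]$. So we may assume that $E$ is non-zero and self-dual with trivial determinant. Let $\lambda$ be the least integer such that $E(\lambda)$ is generated in codimension one. We have to bound $\lambda$.

The support of the cokernel of $H^0(E(\lambda-1))\otimes\sO_D(1-\lambda)\to E$ contains a prime divisor $B$. Let $Q$ be the restriction of this cokernel to $B$, modulo its $\sO_B$-torsion, and let $E'=\ker(E\to Q)$. Then $E'$ is reflexive and $H^0(E'(\lambda-1))=H^0(E(\lambda-1))$. Since $D$ has no small divisors,
\[
c_1(E')\cdot H^{\dim D-1}\leq-\deg B\leq-\deg D/e .
\]

Cut $D$ successively by general hypersurfaces of sufficiently large degree, down to a surface $S$ and then to a curve $\Gamma\subseteq S$. By the Mehta--Ramanathan theorem \cite[Thm.~7.2.1]{HL}, the normalized Harder--Narasimhan slopes of $E$ do not change. The sheaves $E'$ and $E$ remain reflexive and the map between them remains injective. In particular, both are locally free on $S$. The Enriques--Severi--Zariski lemma gives $H^0(D,E(\lambda-1))=H^0(S,E(\lambda-1)|_S)$, so all of these sections lie in $E'(\lambda-1)|_S$. Finally, $E(\lambda)|_S$ is generated outside a finite set, and hence is generated by $r+1$ general sections outside a finite set.

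Choose $m_Z\geq 0$ with $\omega_Z^{-1}(m_Z-n)$ ample. Spread out $Z$, $S$, $\Gamma$ and the above data on $S$ over a finitely generated subring of $\CC$, and pass to a general geometric closed point, of characteristic $p$. All the properties just listed on $S$ and $\Gamma$ persist, as do the Chern numbers and the ampleness. For a vector bundle $G$ on a smooth projective curve, there is a constant $\gamma$, depending only on the rank and the genus, such that the unnormalized maximal slopes satisfy
\[
\mu_{\max}(G^{(q)})/q\leq\mu_{\max}(G)+\gamma/(p-1)
\]
for all $q$ \cite[Cor.~2.5]{Langer}. We may take $p$ as large as we like. Then the Main Lemma applies with $\mu=M+1$, $\eta=1/e$ and $\kappa=\kappa(E)$, and gives the required bound.
\end{proof}

Theorem~\ref{T:uniform}\ref{TI:ext} follows from the next lemma, after enlarging $A$.

\begin{lemma}\label{L:matrix}
Let $E$ be a reflexive sheaf of rank $r$ on a complete intersection $D$. Suppose that $E(m)$ and $E^\vee(m)$ are generated in codimension one, where $0\leq 2m(r+1)<d(D)$. Then there are maps
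\[
\Psi\colon\sO_Z(-m)^{\oplus(r+1)}\to\sO_Z(m)^{\oplus(r+1)},\qquad
\sO_D(-m)^{\oplus(r+1)}\xrightarrow{\ \pi\ }E\xrightarrow{\ \iota\ }\sO_D(m)^{\oplus(r+1)}
\]
with $\Psi|_D=\iota\pi$ and $\det\Psi=0$. The open set where $\Psi$ has rank $r$ contains all points of $D$ of codimension at most one. Near these points, $\iota$ identifies $E$ with the restriction of the vector bundle $\operatorname{im}\Psi$.
\end{lemma}
\begin{proof}
Define $\pi$ and $\iota$ by $r+1$ general sections of $E(m)$ and $E^\vee(m)$, respectively. Outside a subset of codimension $2$, the sheaf $E$ is locally free, $\pi$ is surjective and $\iota$ is a locally split injection. By Lemma~\ref{L:forms}, the matrix $\iota\pi$ lifts to a matrix $\Psi$ on $Z$. Its determinant has degree $2m(r+1)$ and vanishes on $D$, so it is zero by the same lemma. Where $\Psi$ has rank $r$, its image is a subbundle whose formation commutes with base change.
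\end{proof}

\begin{definition}
A coherent sheaf on $D$ is \emph{$m$-bounded} if its reflexive hull $E$ has rank at most $m$, and $E(m)$ and $E^\vee(m)$ are generated in codimension one.
\end{definition}

Duals and direct summands of $m$-bounded sheaves are $m$-bounded. The direct sum and the tensor product of two $m$-bounded sheaves are $m'$-bounded, with $m'$ depending only on $m$.

\section{Ultraproducts}\label{S:ultra}
Fix $j\in\{1,2\}$ and a sequence of complete intersections $D_i\subseteq Z$ such that $D_i$ is $(j,i)$-admissible. Fix a non-principal ultrafilter on the index set; ``almost all'' refers to it. Let $k$ be the ultrapower of $\CC$ and let $K$ be the function field of $Z_k$.

A scheme, coherent sheaf or morphism $W$ of finite presentation over $k$ is defined over a finitely generated $\CC$-subalgebra $k_0\subseteq k$. The inclusion of $k_0$ is represented by a sequence of $\CC$-points of $\Spec k_0$. Taking fibers gives \emph{specializations} $W_i$, well defined for almost all $i$. Every non-empty open subset of $\Spec k_0$ contains almost all of these points. Hence constructible properties of $W$ pass to almost all $W_i$ \cite[IV.8--9]{EGA}. In particular, admissibility gives:
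\begin{equation}\label{E:proper}
\parbox{0.84\textwidth}{if $W\subseteq Z_k$ is closed of codimension at least $t$, where $t\leq j+1$, then $W_i\cap D_i$ has codimension at least $t$ in $D_i$ for almost all $i$.}
\end{equation}

Let $\Omega_i$ be an algebraic closure of the function field of $D_i$ and let $\Omega$ be the ultraproduct of the $\Omega_i$. Since $Z$ has a finite affine cover, the points $\Spec\Omega_i\to Z$ define a morphism $\Spec\Omega\to Z_k$. Its image is the generic point by \eqref{E:proper}, so $K\subseteq\Omega$.

Let $x_i\in D_i$ be points of codimension at most $j$. Embed the strict henselization of $\sO_{D_i,x_i}$ in $\Omega_i$ and let $R'\subseteq\Omega$ be the ultraproduct of these rings. It is a local domain with a morphism $\Spec R'\to Z_k$. Let $z$ be the image of the closed point and put $R=\sO_{Z_k,z}$. A closed subset $W\subseteq Z_k$ contains $z$ if and only if $x_i\in W_i$ for almost all $i$.

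\begin{lemma}\label{L:flat}
We have $\dim R\leq j$, and $R\to R'$ is faithfully flat.
\end{lemma}
\begin{proof}
The first assertion is \eqref{E:proper} with $t=j+1$. Thus $R$ is a regular local ring of dimension at most $2$, and every prime $\mathfrak p\subseteq R$ is generated by a regular sequence $a_1,\dots,a_t$. Apply \eqref{E:proper} to the closure of $\mathfrak p$. For almost all $i$, the specializations of $a_1,\dots,a_t$ generate an ideal of height $t$ in the regular local ring $\sO_{D_i,x_i}$. So they form a regular sequence there, and hence $a_1,\dots,a_t$ is a regular sequence in $R'$. The Koszul complex gives $\operatorname{Tor}_1^R(R/\mathfrak p,R')=0$. As this holds for all $\mathfrak p$, the local homomorphism $R\to R'$ is flat.
\end{proof}

A \emph{bounded sequence} $E=(E_i)$ consists of reflexive sheaves $E_i$ on $D_i$ that are $m$-bounded for a fixed $m$. Let $E_\Omega$ be the ultraproduct of the vector spaces $E_i\otimes\Omega_i$. Fix a non-zero $\ell\in H^0(Z,\sO(1))$. Let $E_K\subseteq E_\Omega$ be the $K$-span of all elements $(s_i/\ell^a)$, where $a$ is independent of $i$ and $s_i\in H^0(D_i,E_i(a))$.

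\begin{lemma}\label{L:form}
Let $E$ and $G$ be bounded sequences.
\begin{enumerate}
\item\label{LI:form} The map $E_K\otimes_K\Omega\to E_\Omega$ is bijective.
\item\label{LI:functor} A sequence of homomorphisms $E_i\to G_i$ maps $E_K$ into $G_K$. The space attached to the sequence $(E_i\otimes G_i)^{\vee\vee}$ is $E_K\otimes_KG_K$.
\item\label{LI:lattice} There is a reflexive sheaf $\widetilde E$ on $Z_k$, with generic fiber $E_K$ and locally free locus $U_E$, and for almost all $i$ there are isomorphisms $\widetilde E_i|_{D_i\cap U_{E,i}}\cong E_i|_{D_i\cap U_{E,i}}$ that induce the bijection in \ref{LI:form}.
\end{enumerate}
\end{lemma}
\begin{proof}
Almost all $E_i$ have the same rank $r$, and Lemma~\ref{L:matrix} provides $\Psi_i$, $\pi_i$ and $\iota_i$. The $\Psi_i$ lie in a fixed finite-dimensional vector space, so they are the specializations of a matrix $\Psi$ on $Z_k$, of generic rank $r$. Trivialize $\sO(1)$ generically by $\ell$. Then $(\iota_i)$ identifies $E_\Omega$ with $\Psi\Omega^{r+1}$. The image of $E_K$ contains the columns of $\Psi$, and it lies in $K^{r+1}$ by Lemma~\ref{L:forms}. It therefore equals $\Psi K^{r+1}$, which proves \ref{LI:form}.

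The first part of \ref{LI:functor} holds by definition. In the second part, the space in question contains $E_K\otimes_KG_K$, and the dimensions agree by \ref{LI:form}.

For \ref{LI:lattice}, take $\widetilde E=(\operatorname{im}\Psi)^{\vee\vee}$. Lemma~\ref{L:matrix} gives the isomorphisms outside codimension $2$. They extend because both sides are reflexive.
\end{proof}

\section{Extension of morphisms}\label{S:extension}
Let $X$ be an algebraic stack of finite presentation over $\CC$ and let $Y\subseteq X$ be a locally closed substack with affine diagonal. We first construct a coherent sheaf $\sF_Y$ on $X$.

Choose a smooth surjection $V\to Y$ with $V$ an affine scheme. This morphism is affine, and $V_1=V\times_YV$ is an affine scheme. Let $A$ and $B$ be the pushforwards of $\sO_V$ and $\sO_{V_1}$ to $X$. Then $A|_Y$ is a smooth and faithfully flat $\sO_Y$-algebra, and $B|_Y=A|_Y\otimes A|_Y$. Choose finite sets $\Sigma\subseteq\Gamma(X,A)=\Gamma(V,\sO)$ and $\Sigma_1\subseteq\Gamma(X,B)=\Gamma(V_1,\sO)$ of $\CC$-algebra generators.

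The sheaf $A$ is the union of its coherent subsheaves \cite[Prop.~15.4]{LMB}. Choose a coherent $F\subseteq A$ so large that it contains $\Sigma$, that $F|_Y$ generates the algebra $A|_Y$, and that the image of $F\otimes F\to B$ contains $\Sigma_1$ over $Y$. Choose $N$ such that the kernel of $\Sym(F|_Y)\to A|_Y$ is generated by its part in $\Sym^{\leq N}$. Let $F'$ be the image of $\Sym^{\leq N}F\to A$. Let $F''\subseteq B$ be generated by $\Sigma_1$ and the image of $F\otimes F$. We set
\[
\sF_Y=F\oplus F'\oplus F''.
\]

A smooth surjection of schemes $P\to T$, together with a morphism of groupoids
\begin{equation}\label{E:groupoid}
(P\times_TP\rightrightarrows P)\longrightarrow(V_1\rightrightarrows V),
\end{equation}
defines a morphism $T\to Y$ by descent. Every $f\colon T\to Y$ arises in this way from $P=T\times_YV=\Spec_T f^*A$.

If $f\colon D\to X$ maps the generic point into $Y$, then $f^{-1}(Y)$ is an open subscheme of $D$. We denote it by $D^\circ$.

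\begin{theorem}\label{T:low}
For every $m$ and $j\in\{1,2\}$ there is a $\Delta$ with the following property. Let $D\subseteq Z$ be $(j,\Delta)$-admissible. Let $f\colon D\to X$ map the generic point into $Y$, and assume that $f^*\sF_Y$ is $m$-bounded. Then there are an open subset $U\subseteq Z$, containing all points of $D^\circ$ of codimension at most $j$, and a morphism $g\colon U\to Y$ with $g|_{D^\circ\cap U}\cong f|_{D^\circ\cap U}$.
\end{theorem}
\begin{proof}
Suppose not. Choose a counterexample $(D_i,f_i)$ for each $\Delta=i$ and use the notation of Section~\ref{S:ultra}. The reflexive hulls of $f_i^*F$, $f_i^*F'$ and $f_i^*F''$ form bounded sequences $E$, $E'$ and $E''$.

A sequence of morphisms from spectra of strictly henselian local rings to $Y$ defines a morphism from the spectrum of their ultraproduct to $Y$. Indeed, the morphisms lift to the affine scheme $V$, and two sequences of lifts are related by a sequence of points of the affine scheme $V_1$. The pullback of a coherent sheaf is the ultraproduct of its pullbacks, by finite presentation. In particular, the geometric generic points of the $D_i$ give $\varphi\colon\Spec\Omega\to Y$ with $\varphi^*F=E_\Omega$, and similarly for $F'$ and $F''$.

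\medskip\noindent\emph{Step 1: construction of the extension.}
The algebra $A_\Omega=\varphi^*A$ is the quotient of $\Sym E_\Omega$ by the ideal generated by the kernel of $\Sym^{\leq N}E_\Omega\to E'_\Omega$. By Lemma~\ref{L:form}, this linear map is defined over $K$. So $A_\Omega=A_K\otimes_K\Omega$, where
\[
A_K=\Sym(E_K)/(J),\qquad J=\ker(\Sym^{\leq N}E_K\to E'_K).
\]
The elements of $\Sigma$ give elements of $E_K$, and those of $\Sigma_1$ give elements of $E''_K$. The latter lift to $E_K\otimes_KE_K$, since $F\otimes F\to F''$ is surjective over $Y$. Hence the homomorphisms defining \eqref{E:groupoid} for $\varphi$ factor as
\begin{equation}\label{E:generic}
\Gamma(V,\sO)\to A_K,\qquad\Gamma(V_1,\sO)\to A_K\otimes_KA_K .
\end{equation}

Let $\sA$ be the $\sO_{Z_k}$-subalgebra of the constant sheaf $A_K$ generated by the image of $\widetilde E$. It is quasi-coherent and of finite type. Let $U\subseteq Z_k$ be the set of points $z$ such that
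\begin{itemize}
\item $\widetilde E_z$ is free,
\item $\sA_z$ is smooth and faithfully flat over $\sO_{Z_k,z}$, and
\item the maps \eqref{E:generic} send $\Sigma$ into $\sA_z$ and $\Sigma_1$ into $\sA_z\otimes\sA_z$.
\end{itemize}
This set is open by standard limit arguments. Let $P=\Spec_U(\sA|_U)$. The maps \eqref{E:generic} define a morphism of groupoids \eqref{E:groupoid} with $T=U$, because flatness allows us to check the required identities over $\Omega$. Specializing these data gives morphisms $g_i\colon U_i\to Y$ for almost all $i$.

\medskip\noindent\emph{Step 2: almost all $U_i$ contain every point of $D_i^\circ$ of codimension at most $j$.}
Otherwise we can choose such points $x_i\notin U_i$ for almost all $i$. Form $z$, $R$ and $R'$ as in Section~\ref{S:ultra}, so that $z\notin U$. The $f_i$ define an extension $\varphi'\colon\Spec R'\to Y$ of $\varphi$. The algebra $A'=\varphi'^*A$ is smooth and faithfully flat over $R'$, and is contained in $A_\Omega$.

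As $\dim R\leq 2$, the reflexive module $\widetilde E_z$ is free. By Lemma~\ref{L:form}\ref{LI:lattice}, $\widetilde E_z\otimes_RR'$ is the ultraproduct of the \'etale stalks of the $E_i$ at the $x_i$. We claim that its image in $A_\Omega$ generates exactly the $R'$-algebra $A'$. This image contains that of $\varphi'^*F$, which generates $A'$. Conversely, the cokernel of $f_i^*F\to E_i$ is supported in codimension at least $2$. So there are $a,b\in R'$, with $a\neq 0$ and $b$ a non-zero-divisor modulo $a$, such that $ay,by\in A'$ for every $y$ in the image of $\widetilde E_z\otimes_RR'$. Since $b(ay)=a(by)$ and $A'$ is flat, we get $ay\in aA'$. Thus $y\in A'$, which proves the claim.

By Lemma~\ref{L:flat}, the maps $\sA_z\otimes_RR'\to A_K\otimes_RR'\to A_\Omega$ are injective. The claim now gives
\[
\sA_z\otimes_RR'=A'.
\]
By faithfully flat descent, $\sA_z$ is smooth and faithfully flat over $R$. Faithful flatness also gives $K\cap R'=R$ in $\Omega$. Hence $(M\otimes_RK)\cap(M\otimes_RR')=M$ for every flat $R$-module $M$. We apply this to $\sA_z$ and $\sA_z\otimes_R\sA_z$. As $\Sigma$ maps into $A'$ and $\Sigma_1$ maps into $A'\otimes_{R'}A'$, the third condition defining $U$ holds at $z$. So $z\in U$, a contradiction.

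\medskip\noindent\emph{Step 3: almost all $g_i$ extend $f_i$.}
On $D_i^\circ\cap U_i$ we have two flat algebras, the restrictions of $\sA_i$ and of $f_i^*A$. For almost all $i$, a basis of $J$ specializes, at the generic point of $D_i$, to a basis of the kernel of $\Sym^{\leq N}E_i\to E'_i$. This identifies the generic fibers of the two algebras. Both algebras are generated by the image of $E_i$ in this generic fiber. For the first this is Lemma~\ref{L:form}\ref{LI:lattice}, and for the second it is the argument with $a$ and $b$ above. So they are equal.

For almost all $i$, the two morphisms of groupoids \eqref{E:groupoid} agree generically on the finite sets $\Sigma$ and $\Sigma_1$, by construction. By flatness they are equal. Thus $g_i\cong f_i$ on $D_i^\circ\cap U_i$. Together with Step~2, this contradicts the choice of $(D_i,f_i)$.
\end{proof}

In higher codimension, no boundedness is needed.

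\begin{proposition}\label{P:high}
Let $Z^\circ$ be a smooth variety, $D^\circ\subseteq Z^\circ$ a smooth closed subvariety and $U\subseteq Z^\circ$ an open subset such that $D^\circ\setminus U$ has codimension at least $3$ in $D^\circ$. Let $f\colon D^\circ\to Y$ and $g\colon U\to Y$ be isomorphic on $D^\circ\cap U$. Then $f$ extends to a Zariski neighborhood of $D^\circ$.
\end{proposition}
\begin{proof}
Delete from $Z^\circ$ the components of $Z^\circ\setminus U$ that miss $D^\circ$. Since $Z^\circ$ is smooth, the remaining ones have codimension at least $3$. If $T\to Z^\circ$ is flat, then $\sO_T$ is the pushforward of $\sO_{T_U}$. As $Y$ has affine diagonal, an isomorphism over $T_U$ between two morphisms $T\to Y$ extends uniquely to $T$. The same is true for $D^\circ\cap U\subseteq D^\circ$. Therefore local extensions of $g$ glue, and any extension restricts to $f$.

It is enough to extend $g$ to $T=\Spec R$, where $R$ is the completed local ring of $Z^\circ$ at a closed point $x\in D^\circ$. Indeed, by the previous paragraph such an extension carries a descent datum along $T\to\Spec\sO_{Z^\circ,x}$. This datum is effective \cite[Cor.~10.7]{LMB}, and the result spreads out to a neighborhood of $x$.

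Let $I\subseteq R$ be the ideal of $D^\circ$, let $T_l=\Spec R/I^{l+1}$, and let $U_l\subseteq T_l$ be the preimage of $U$. The ring $R/I$ is regular and $T_0\setminus U_0$ has codimension at least $3$. So $H^0(U_0,\sO)=R/I$ and $H^1(U_0,\sO)=0$. The modules $I^l/I^{l+1}$ are free over $R/I$, and hence $H^0(U_l,\sO)=R/I^{l+1}$.

Lift $f|_{T_0}$ to $v_0\colon T_0\to V$. This gives a section over $U_0$ of the smooth morphism $T_U\times_{g,Y}V\to T_U$. The successive obstructions to extending it over the $U_l$ lie in
\[
H^1\bigl(U_0,(v_0^*\Omega_{V/Y})^\vee\otimes I^l/I^{l+1}\bigr).
\]
These groups vanish because the coefficients are free. We obtain compatible lifts $U_l\to V$ of $g$. Since $V$ is affine, they come from a morphism $T\to V$. Let $\hat g\colon T\to Y$ be the induced morphism.

The scheme $Q=\Isom(g,\hat g)$ is affine over $T_U$, so $Q=\Spec\Gamma(Q,\sO)\times_TT_U$. It has compatible sections over the $U_l$. They define a homomorphism of $R$-algebras $\Gamma(Q,\sO)\to\varprojlim R/I^{l+1}=R$, and hence a section of $Q\to T_U$. Thus $\hat g$ extends $g$.
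\end{proof}

\section{Applications}
We now prove the remaining results of the introduction.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $Y=X$ and $\sF=\sF_X$. When $d(D)$ is large, $D$ has no small divisors (Proposition~\ref{P:admissible}). By Theorem~\ref{T:uniform}, $f^*\sF$ is $m$-bounded, with $m$ depending only on $C$ and $(Z,H)$. Let $j=2$ in case \ref{TI:nbhd} and $j=1$ in case \ref{TI:codim}, and let $\Delta$ be given by Theorem~\ref{T:low}. By Proposition~\ref{P:admissible}, $D$ is $(j,\Delta)$-admissible when $d(D)$ is large. Theorem~\ref{T:low} now gives \ref{TI:codim}. Together with Proposition~\ref{P:high}, it gives \ref{TI:nbhd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:affstab}]
By \cite[Prop.~8.2]{HR}, $X$ is a finite union of locally closed substacks $Y$ with affine diagonal. Let $\sF$ be the direct sum of the $\sF_Y$. The generic point of $D$ maps into one of the $Y$, and $m$-boundedness passes to direct summands. Now argue as above, with $j=1$.
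\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:quotient}]
The scheme $W$ is an invariant open subscheme of an affine $\GL_r$-scheme $W'$ of finite type. If $g\colon U\to[W'/\GL_r]$ extends $f|_{D\cap U}$, then $g^{-1}(X)$ contains $D\cap U$. So we may assume that $W$ is affine.

In the construction of $\sF_X$, take $V=W$. Then $A$ is associated with the regular representation of $\GL_r$, and we can choose $F$ to be associated with a finite-dimensional subrepresentation. The sheaves $F'$ and $F''$ are then also associated with representations. Thus $\sF_X$ is a direct summand of a finite sum of tensor products of the tautological bundle $\sE$ and its dual. By Theorem~\ref{T:uniform}, a bound on $h(f^*\sE)$ makes $f^*\sF_X$ $m$-bounded for a fixed $m$. This is all that was used in the proof of Theorem~\ref{T:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:DM}]
The stack $X$ has the resolution property \cite{Kresch}, so it is of the form in Corollary~\ref{C:quotient} \cite{Totaro,Gross}. Let $\sE$ be the tautological bundle. There is a finite surjection $X'\to X$ from a scheme \cite[Thm.~16.6]{LMB}, and $L$ is ample on $X'$. Choose $a>0$ such that $(\sE\oplus\sE^\vee)\otimes L^{a}$ is globally generated on $X'$. Its pullback $G$ to $D$ is nef, and so is $\xi=c_1(f^*L)$.

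It follows that the slopes of $f^*\sE$ lie in $[-aC,aC]$, and that $(c_1(G)^2-c_2(G))\cdot H^{\dim D-2}\geq 0$ \cite[Thm.~8.2.1]{Laz}. We have $c_1(G)=2ra\xi$ and $\ch_2(G)=2\ch_2(f^*\sE)+ra^2\xi^2$. Hence
\[
\kappa(f^*\sE)\leq(r^2+r/2)\,a^2\,\frac{\xi^2\cdot H^{\dim D-2}}{\deg D}\leq(r^2+r/2)\,a^2C^2,
\]
by the Hodge index theorem. So $h(f^*\sE)$ is bounded and Corollary~\ref{C:quotient} applies.
\end{proof}

\section{Counterexamples}\label{S:counter}
We show that the hypotheses of Theorem~\ref{T:main} on the dimension and on the diagonal are needed. Throughout, $D\subseteq\PP^{s+1}$ is a smooth hypersurface of degree $d\geq 2$. In the first two examples $X$ is $B\GL_r$, and we exhibit bundles whose slopes and normalized classes $c_1^2$ and $\ch_2$ are bounded independently of $d$. The bundles associated with them by a fixed representation then have bounded height, so no choice of $\sF$ excludes them.

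\begin{example}
Part \ref{TI:nbhd} fails for every surface $D$, and for special $D$ of dimension $3$ and $4$. Suppose that $D$ contains a linear space $W$ of dimension $s-2$. This is always true for $s=2$, and is true for Fermat hypersurfaces when $s=3,4$. The three linear forms defining $W$ give an exact sequence
\[
0\to E\to\sO_D^{\oplus 3}\to I_{W/D}(1)\to 0 .
\]
Here $E$ is a vector bundle of rank $2$ with slopes in $[-1,0]$, $c_1(E)=-H$ and $c_2(E)=H^2-[W]$. If $E$ extended to a neighborhood of $D$, then $c_2(E)$ would be an integer multiple of $H^2$. But its degree is $d-1$, which is not divisible by $d$.
\end{example}

\begin{example}
Part \ref{TI:codim} fails for special surfaces. Let $s=2$ and let $W\subseteq D$ be a line. Then $E=\sO_D(W)$ has $\mu(E)=1/d$ and $\kappa(E)=(d-2)/(2d)$. Every line bundle on an open subset of $\PP^3$ is a power of $\sO(1)$. As $E$ has degree $1$, it is not such a power on the complement of a finite subset of $D$.
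\end{example}

\begin{example}
Part \ref{TI:nbhd} fails for quasi-affine diagonals, for every $s\geq 2$ and every $D$. Let $X$ be $\PP^s$ with a point $o$ doubled. Let $\pi\colon D\to\PP^s$ be a general linear projection, so that $\pi^{-1}(o)$ consists of $d$ points. Lift $\pi$ to a morphism $f\colon D\to X$ whose image contains both copies of $o$.

For any coherent sheaf $\sF$ on $X$, the reflexive hull of $f^*\sF$ is the pullback along $\pi$ of a fixed reflexive sheaf on $\PP^s$. Since $\pi$ is finite and flat, $h(f^*\sF)$ is independent of $D$.

Suppose that $g\colon U\to X$ extends $f$ to a neighborhood of $D$. The complement of $U$ is finite, so the composition $U\to\PP^s$ is given by linear forms and is the same projection. Its fiber over $o$ is an open subset of a line that contains $\pi^{-1}(o)$. This fiber is connected, so it maps to a single copy of $o$, a contradiction.
\end{example}

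\end{document}
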